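# The pressure is exactly C² on the Walters and Bowen classes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the regularity of the topological pressure on the Walters and Bowen classes, where no spectral gap is available. The pressure is twice continuously Fréchet differentiable there, and also on the larger space of quasimorphisms. Its Hessian is the variance in a central limit theorem. This is optimal: for a generic potential, even one with summable variations, the second derivative in the inverse temperature is not Hölder continuous at any nonzero point. We also prove that local observables have summable correlations, and that every Manhattan curve of a hyperbolic group is C².

## 1. Introduction

### 1.1 Setting

We treat two cases together.

- **(F)** The alphabet $M$ is a compact metric space with at least two points, $m$ is a fully supported Borel probability measure on $M$, and all words are admissible.
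- **(S)** $M$ is finite with at least two letters, $m$ is counting measure, and admissibility is given by a primitive 0–1 transition matrix.

Let $W_n$ be the set of admissible words of length $n$, $\Omega$ the space of admissible one-sided sequences, and $\sigma$ the shift. Put $S_nf=\sum_{j<n}f\circ\sigma^j$ and
$$\operatorname{var}_nf=\sup\{|f(x)-f(y)|:x_i=y_i\text{ for }i\le n\}.$$
We consider three Banach spaces $\mathcal S\subset\mathcal W\subset\mathcal B$ of continuous real potentials.

- The *Bowen space* $\mathcal B$ has norm $\|f\|_\infty+\sup_n\operatorname{var}_n(S_nf)$.
- The *Walters space* $\mathcal W$ is the closed subspace on which $\sup_{n,\,w\in W_n}|S_nf(wx)-S_nf(wy)|\to0$ uniformly as $d(x,y)\to0$. In case (F) this is the weak Walters class of [CS].
- The space $\mathcal S$ of *summable variations* has norm $\|f\|_\infty+\sum_n\operatorname{var}_nf$.

A *quasimorphism* is a real Borel function $\phi$ on $\bigcup_{n\ge1}W_n$ with
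$$\|\phi\|=\sup_{W_1}|\phi|+\sup_{uv\text{ admissible}}|\phi(uv)-\phi(u)-\phi(v)|<\infty .$$
Quasimorphisms form a Banach space $\mathcal Q$, and $|\phi(w)|\le|w|\,\|\phi\|$. The pressure is
$$P(\phi)=\lim_{n\to\infty}\frac1n\log\int_{W_n}e^{\phi}\,dm^n .$$
We call $\phi$ *trivial* if, for some constant $c$, the function $\phi(w)-c|w|$ is essentially bounded uniformly in $|w|$.

Each $\phi$ has a stationary Gibbs measure $\mu_\phi$ (Lemma 2.1), with expectation $E_\phi$ and coordinate process $(X_i)_{i\in\mathbb Z}$. For $\psi\in\mathcal Q$ write $\psi(a,b)=\psi(X_{a+1}\cdots X_b)$ and $\psi_n=\psi(0,n)$.

For $f\in\mathcal B$ set $\phi_f(w)=S_{|w|}f(wz)$. Here $z$ is a fixed sequence in case (F), and a fixed admissible continuation of the last letter of $w$ in case (S). Both $\|\phi_f\|$ and $|\phi_f(x_1\cdots x_n)-S_nf(x)|$ are at most $\|f\|_{\mathcal B}$. Thus $P(\phi_f)$ is the usual pressure $P(f)$ and $\mu_{\phi_f}$ is the equilibrium state of $f$. Results on $\mathcal Q$ therefore apply to $\mathcal S$, $\mathcal W$ and $\mathcal B$.

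### 1.2 Previous results

Cioletti and Silva [CS] proved the Ruelle–Perron–Frobenius theorem on $\mathcal W$ for compact alphabets. They proved that $P$ is analytic on Hölder spaces, and they exhibited Walters potentials without a spectral gap. This leaves two questions. How regular is the pressure on $\mathcal W$? Which statistical consequences of a spectral gap survive?

To my knowledge, the best general regularity known was $C^1$. It comes from uniqueness of equilibrium states [Bo, W1, W2]. For quasi-Bernoulli measures, almost additive potentials and quasimorphisms, see [He], [BD] and, most recently, [CCCR].

Dobrushin [Do] and Cassandro–Olivieri [CO] proved analyticity under stronger norms on many-body interactions. Dobrushin and Martirosyan showed that analyticity can fail when such interactions are measured in the supremum norm; see [EF].

The central limit theorem for general quasimorphisms was known for random walks [BH] and for Markov measures [CR]. The correlation bounds of [BFG, Po] require quantitative hypotheses on the variations. Mixing without a rate determines the variance of a sum only up to a slowly varying factor [Ib], so it does not exclude a second-order phase transition.

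### 1.3 New results

**Theorem 1 (no second-order phase transitions).** The pressure is twice continuously Fréchet differentiable on $\mathcal Q$, hence on $\mathcal B$, $\mathcal W$ and $\mathcal S$. For $\phi,\psi\in\mathcal Q$,
$$DP(\phi)\psi=\lim_n\tfrac1nE_\phi\psi_n,\qquad D^2P(\phi)(\psi,\psi)=\lim_n\tfrac1n\operatorname{Var}_\phi\psi_n .$$
Under $\mu_\phi$, the variable $(\psi_n-nDP(\phi)\psi)/\sqrt n$ converges in law, with all moments, to a centred Gaussian of variance $D^2P(\phi)(\psi,\psi)$. This variance vanishes if and only if $\psi$ is trivial.

**Theorem 2 (optimality).** Let $\mathcal E$ be $\mathcal S$, $\mathcal W$ or $\mathcal B$. Let $\omega:(0,\infty)\to(0,\infty)$ be nondecreasing with $\omega(0+)=0$. For a residual set of $f\in\mathcal E$, the function $p_f(\beta)=P(\beta f)$ satisfies
$$\limsup_{t\downarrow0}\frac{|p_f''(\beta+t)-p_f''(\beta)|}{\omega(t)}=\infty\qquad\text{for every }\beta\ne0 .$$
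In particular, $P$ is nowhere analytic on the Walters space.

**Theorem 3 (decay of correlations).** Let $\phi\in\mathcal Q$. Let $\mathcal L$ be the normalized Ruelle operator, that is, the adjoint of $g\mapsto g\circ\sigma$ on $L^2(\Omega,\mu_\phi)$. If $g\in L^2$ has mean zero and depends on the first $r$ coordinates, then
$$\sum_{d\ge0}|E_\phi[g\cdot g\circ\sigma^d]|\le Cr\|g\|_2^2,\qquad \sum_{d\ge1}\frac{\|\mathcal L^dg\|_2}{\sqrt d}\le C\sqrt r\,\|g\|_2 .$$
The constant depends only on the shift and on an upper bound for $\|\phi\|$.

There is also a geometric consequence. Let $\Gamma$ be a non-elementary hyperbolic group with identity $o$. Let $\mathcal D_\Gamma$ be the set of left-invariant hyperbolic pseudometrics quasi-isometric to a word metric. The *Manhattan curve* $\theta(a)$ of $d,d_*\in\mathcal D_\Gamma$ is the abscissa of convergence in $b$ of
$$\sum_{x\in\Gamma}e^{-ad_*(o,x)-bd(o,x)} .$$
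Cantrell and Tanaka [CT] proved that $\theta$ is always $C^1$, and that it is $C^2$ for pairs of strongly hyperbolic metrics or of word metrics.

**Corollary 4.** Every such Manhattan curve is $C^2$. Moreover $\theta''>0$ everywhere, unless $d_*-\tau d$ is bounded for some $\tau>0$. On a nonabelian free group of finite rank there is a pair for which $\theta''$ is not differentiable at any $a\neq0$.

Applied to the pseudometrics dual to filling geodesic currents on a closed surface, this answers the $C^2$ part of [JM, Question 7.20]. We do not address analyticity for currents.

### 1.4 The main idea

Let $c_d=I(X_0;X_d\mid X_1,\dots,X_{d-1})$ be the conditional mutual information under $\mu_\phi$, and put
$$a_k=\Big(\sum_{2^k<d\le2^{k+1}}d\,c_d\Big)^{1/2}.$$
The interaction across any cut of the sequence is bounded, which immediately gives $\sum a_k^2<\infty$. Our main estimate, Proposition 3.4, is that in fact
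$$\sum_ka_k<\infty .$$

To prove it we follow the *extreme* interaction over all cuts in a block as the block grows. It behaves like the maximum of a branching random walk with steps of size $a_k$. We adapt the tightness argument of Dekking and Host [DH] to show that it can stay bounded only if the steps are summable.

## 2. Gibbs measures

All Gibbs measures below belong to quasimorphisms in a fixed, arbitrarily large open ball of $\mathcal Q$. Unless stated otherwise, constants $C$ and those implicit in $\asymp$ depend only on the shift and this ball.

Let $\mathcal F(a,b)=\sigma(X_i:a<i\le b)$. Fix $N_0\ge1$ such that any two letters can be joined by a word of length $N_0$, and fix $k_0$ with $2^{k_0}\ge N_0$. For a stationary measure $\mu$, we write $\mu(w)$ for the density of its marginal with respect to $m^{|w|}$. Statements about densities hold almost everywhere.

**Lemma 2.1.** There is a unique stationary probability measure $\mu=\mu_\phi$ on admissible sequences with
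$$\mu(w)\asymp e^{\phi(w)-|w|P(\phi)}. \tag{2.1}$$
It is mixing. There is $K>1$, uniform on the ball, such that:

- **(G1)** $K^{-1}\le\mu(uv)/(\mu(u)\mu(v))\le K$ for admissible $uv$.
- **(G2)** The joint law of the coordinates in two disjoint intervals is at most $K$ times the product of their laws. It is at least $K^{-1}$ times that product if at least $N_0$ sites separate the intervals.

Moreover, there are $\gamma_r\to0$, depending on $\phi$, such that:

- **(G3)** If at least $r\ge N_0$ sites separate the intervals, the joint law lies between $e^{-\gamma_r}$ and $e^{\gamma_r}$ times the product.

*Proof.* The construction is standard. Put $Z_n=\int_{W_n}e^\phi dm^n$. Cutting and joining words gives
$$Z_{n+n'}\le CZ_nZ_{n'}\le CZ_{n+N_0+n'}\le CZ_{n+n'} .$$
Hence $P(\phi)$ exists and $Z_n\asymp e^{nP(\phi)}$.

Consider the probability measure $e^\phi m^N/Z_N$ on $W_N$. Its marginal density on an interval of length $n$ is at most $Ce^{\phi(w)-nP(\phi)}$. The matching lower bound holds when the interval is more than $N_0$ sites from both ends. Average these densities over all positions, and take weak-* limits in $L^\infty(m^n)$ along a common subsequence $N\to\infty$. The limits are consistent and stationary, and they satisfy (2.1). Properties (G1) and (G2) follow from (2.1).

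If $B$ is a future tail event, (G2) gives $\mu(A\cap B)\ge K^{-1}\mu(A)\mu(B)$ for all finite-dimensional $A$, hence for all $A$. Taking $A=B^c$ shows that the tail is trivial, so $\mu$ is mixing. Any other stationary measure satisfying (2.1), with any constants, is equivalent to $\mu$ and therefore equals it.

Finally we use Bradley's theorem [Br, Theorem 1]. For a stationary mixing sequence, consider the supremum and the infimum of $\mu(A\cap B)/(\mu(A)\mu(B))$ over past and future events separated by a gap $r$. The theorem says that the supremum tends to $1$ if it is finite for some $r$, and that the infimum tends to $1$ if it is positive for some $r$. With (G2), this gives (G3). ∎

No rate is available in (G3). It nevertheless yields a stability estimate that is uniform in the length of the word.

**Lemma 2.2.** For each $\phi$ there is a nondecreasing function $\varepsilon$ with $\varepsilon(0+)=0$ such that, for all $\eta\in\mathcal Q$ and admissible $w$,
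$$\Big|\log\frac{\mu_{\phi+\eta}(w)}{\mu_\phi(w)}-\eta(w)+|w|\big(P(\phi+\eta)-P(\phi)\big)\Big|\le\varepsilon(\|\eta\|).$$

*Proof.* Fix $r\ge N_0$. Write $x\approx y$ if $|\log(x/y)|$ is at most an absolute constant times $\gamma_r+r\|\eta\|$. Put $z_n=E_\phi e^{\eta_n}$ and $\Lambda=P(\phi+\eta)-P(\phi)$. By (2.1), $\frac1n\log z_n\to\Lambda$. In particular $|\Lambda|\le\|\eta\|$.

Omitting the contribution of $r$ consecutive sites changes $\eta$ by $O(r\|\eta\|)$. So (G3) gives
$$z_{n+n'}\approx z_{n+r+n'}\approx z_nz_{n'} .$$
Subadditivity and superadditivity then give $z_n\approx e^{n\Lambda}$.

In the same way, the marginal density of $e^{\eta_N}\mu_\phi/z_N$ on an interval $(a,a+n]$ more than $r$ sites from both ends is
$$\approx z_{a-r}\,\mu_\phi(w)e^{\eta(w)}\,z_{N-a-n-r}/z_N\approx\mu_\phi(w)e^{\eta(w)-n\Lambda}.$$
Average over positions and pass to a limit as in Lemma 2.1. The limit satisfies the same estimate, so by uniqueness it is $\mu_{\phi+\eta}$. Take $\varepsilon(t)=C\inf_{r\ge N_0}(\gamma_r+rt)$. ∎

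## 3. The main estimate

Call a sequence $x_k(\phi)\ge0$ *stably summable* if $\sum_kx_k(\phi)$ is bounded on our ball and, for each $\phi$ in it,
$$\lim_{l\to\infty}\ \limsup_{\phi'\to\phi}\ \sum_{k\ge l}x_k(\phi')=0 .$$
This property is preserved by sums, by domination, and by convolution with a fixed nonnegative summable sequence on $\mathbb Z$.

### 3.1 Cuts

Put $L(a,b)=\log\mu(X_{a+1}\cdots X_b)$. For $a<p<b$ define
$$\ell_p(a,b)=L(a,b)-L(a,p)-L(p,b),\qquad R_p(a,b)=e^{-\ell_p(a,b)} .$$
By (G1), $R_p(a,b)\in[K^{-1},K]$. If $a'\le a$ and $b'\ge b$, then
$$E[R_p(a',b')\mid\mathcal F(a,b)]=R_p(a,b). \tag{3.1}$$
Indeed, given the word $uv$ on $(a,b]$, the left side is the integral of $\mu(u'u)\mu(vv')/\mu(uv)$ over the extensions $u',v'$. The word $u'uvv'$ is admissible exactly when $u'u$ and $vv'$ are. So the integral equals $\mu(u)\mu(v)/\mu(uv)$.

For $a'\le a<b\le b'$ put
$$\Delta(a',a;b,b')=L(a',b')-L(a',b)-L(a,b')+L(a,b).$$
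This is zero if $a'=a$ or $b'=b$. Otherwise
$$e^{-\Delta}=\frac{R_a(a',b')}{R_a(a',b)}=\frac{R_b(a',b')}{R_b(a,b')} .$$
Thus $|\Delta|\le2\log K$. By (3.1), $e^{-\Delta}$ is a mean-one martingale as $b'$ increases, and also as $a'$ decreases.

With $H_n=-EL(0,n)$ and $H_0=0$, we have $c_d=2H_d-H_{d+1}-H_{d-1}\ge0$. Hence $EL(0,n)=-nH_1+\sum_{0<i<j\le n}c_{j-i}$, and
$$E\ell_p(a,b)=\sum_{a<i\le p<j\le b}c_{j-i},\qquad E\Delta(a',a;b,b')=\sum_{a'<i\le a,\ b<j\le b'}c_{j-i}. \tag{3.2}$$
In particular $\sum_ka_k^2\le\sum_d d\,c_d\le\log K$. Define
$$e_k=\Big(2^k\sum_{d>2^k}c_d\Big)^{1/2},\qquad\text{so that}\qquad e_k\le\sum_{j\ge k}2^{(k-j)/2}a_j . \tag{3.3}$$

If $|\xi|\le2\log K$ and $Ee^{-\xi}=1$, then
$$E\xi=E[e^{-\xi}-1+\xi]\asymp\|\xi\|_2^2\asymp\|1-e^{-\xi}\|_2^2 . \tag{3.4}$$
Together with (3.2), this gives
$$\|1-e^{-\Delta(a',a;b,b')}\|_2^2\le C\min(a-a',\,b'-b)\sum_{d>b-a}c_d . \tag{3.5}$$

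The next lemma says that enlarging the window moves all the cuts of a block by almost the same amount, however large the new window is.

**Lemma 3.1.** Let $n=2^k$, $a\le-n$ and $b\ge2n$. For $0\le p\le n$ put $\xi_p=\ell_p(a,b)-\ell_p(-n,2n)$. Then
$$\big\|\max_p|\xi_p-\xi_0|\big\|_2\le Ce_k .$$
If $b-a\le24n$, then also $\|\max_p|\xi_p|\|_2\le Ce_k$.

*Proof.* Expanding the definitions gives
$$\xi_0-\xi_p=\Delta(a,-n;0,p)+\Delta(p,n;2n,b)-\Delta(0,n;2n,b).$$
For the first term, $e^{-\Delta}$ is a martingale as $p$ increases. For the second, it is a martingale as $p$ decreases. Since $|\Delta|\le K^2|1-e^{-\Delta}|$, Doob's $L^2$ inequality and (3.5) prove the first claim.

By (3.2), $E\xi_0$ is a sum of $c_{j-i}$ over pairs with $a<i\le0$ and $j-i>n$. If $b-a\le24n$, it is at most $24e_k^2$. By (3.1), estimate (3.4) applies to $\xi_0$. This proves the second claim. ∎

### 3.2 Extreme cuts

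For $n=2^k$ and each sign, define
$$U_k^\pm=\max_{0<p\le n}\big(\pm R_p(-n,2n)\big),\qquad u_k^\pm=EU_k^\pm,\qquad s_k^\pm=\|U_k^\pm-u_k^\pm\|_2 .$$

**Lemma 3.2.** The sequence $u_k^\pm$ is nondecreasing, with limit
$$u_\infty^\pm=\sup_{a<0<b}\operatorname{ess\,sup}\big(\pm R_0(a,b)\big).$$
Each of $a_k$, $u_k^\pm$ and $u_\infty^\pm$ is continuous in $\phi$.

*Proof.* Monotonicity follows from (3.1), and the limit is clearly at most the stated supremum.

Conversely, let $a<0<b$, $G\in\mathcal F(a,b)$ and $n=2^k\ge\max(|a|,b)$. For $0<j\le n$, stationarity and (3.1) give
$$E[U_k^\pm\,1_G\circ\sigma^j]\ge E[\pm R_j(-n,2n)\,1_G\circ\sigma^j]=E[\pm R_0(a,b)1_G].$$
Average over $j$ and let $k\to\infty$. Since $|U_k^\pm|\le K$, the ergodic theorem gives $\mu(G)\lim_ku_k^\pm\ge E[\pm R_0(a,b)1_G]$. As $G$ is arbitrary, the formula follows.

By Lemma 2.2, replacing $\phi$ by $\phi+\eta$ changes every $\ell_p(a,b)$ by at most $3\varepsilon(\|\eta\|)+\|\eta\|$, uniformly in $a,p,b$. The null sets of the finite-dimensional marginals do not change. For each fixed length, the ratio of the marginal densities tends uniformly to $1$ as $\eta\to0$. The continuity statements follow. ∎

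**Lemma 3.3.** Fix a sign and omit it from the notation. Put $t_k=e_k+u_{k+3}-u_k$. For $k\ge k_0+3$,
$$s_k\le C\sum_{i\ge-1}2^{-i/2}\,t_{k+3i}.$$

*Proof.* Put $Y_k=U_k-u_k$. For $k\ge k_0$ and $n=2^k$, let $Y=Y_k$ and $Y'=Y_k\circ\sigma^{7n}$. These depend on the windows $(-n,2n]$ and $(6n,9n]$.

Both windows lie in the window $(-8n,16n]$ of $U_{k+3}$, and their cuts are among those of $U_{k+3}$. The second part of Lemma 3.1, applied to each window, gives
$$\max(Y,Y')\le Y_{k+3}+Z,\qquad Z\ge0,\quad\|Z\|_2\le Ct_k . \tag{3.6}$$

Take expectations, using $2\max(Y,Y')=Y+Y'+|Y-Y'|$. This gives $E|Y-Y'|\le Ct_k$, and is the Dekking–Host step. The lower bound in (G2) and Jensen's inequality give $E|Y-Y'|\ge K^{-1}E|Y|$. The upper bound in (G2) then gives
$$E|YY'|\le K(E|Y|)^2\le Ct_k^2 . \tag{3.7}$$

We now bound the two tails in $L^2$. By (3.6), $-Y_{k+3}\le Z+|YY'|^{1/2}$. Hence
$$\|(Y_{k+3})_-\|_2\le Ct_k .$$
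Also by (3.6),
$$Y_+^2+(Y'_+)^2\le\max(Y_+,Y'_+)^2+|YY'|\le\big((Y_{k+3})_++Z\big)^2+|YY'| .$$
Taking expectations and using (3.7), we obtain
$$\sqrt2\,\|(Y_k)_+\|_2\le\|(Y_{k+3})_+\|_2+Ct_k .$$
The $Y_k$ are uniformly bounded, so iteration gives $\|(Y_k)_+\|_2\le C\sum_{i\ge0}2^{-i/2}t_{k+3i}$. Adding the bounds for the two tails proves the lemma. ∎

### 3.3 Summability

**Proposition 3.4.** The sequences $(a_k)$ and $(e_k)$ are stably summable.

*Proof.* Let $q\ge4$ be an integer. Until $q$ is chosen, constants do not depend on it. Put $n=2^k$ and $N=2^{k+q}$. Apply Lemma 3.1 with $(a,b)=(-N,2N)$, and let $\zeta=\max_p|\xi_p-\xi_0|$.

We have $R_p(-N,2N)=R_p(-n,2n)e^{-\xi_p}$. Evaluate this at a cut maximizing $R_p(-n,2n)$, and at one minimizing it. This gives
$$U^+_{k+q}\ge U_k^+e^{-\xi_0-\zeta},\qquad |U^-_{k+q}|\le|U_k^-|e^{-\xi_0+\zeta}.$$
Since $\log$ is $K$-Lipschitz on $[K^{-1},K]$,
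$$|\xi_0|\le\zeta+K\sum_\pm|U^\pm_{k+q}-U^\pm_k| .$$

On the other hand, (3.2) gives
$$E\xi_0\ge\sum_{4n<d\le N}d\,c_d=\sum_{j=k+2}^{k+q-1}a_j^2 .$$
By (3.4) and the Cauchy–Schwarz inequality,
$$\frac1{\sqrt q}\sum_{j=k+2}^{k+q-1}a_j\le C\|\xi_0\|_2\le Ce_k+C\sum_\pm\big(s_k^\pm+s_{k+q}^\pm+u_{k+q}^\pm-u_k^\pm\big). \tag{3.8}$$

Fix $l\ge k_0$ and a large $J$, and put
$$\Sigma=\sum_{j=l}^Ja_j,\qquad\delta_l=\sum_\pm(u_\infty^\pm-u_l^\pm),\qquad a_J^*=\sup_{j>J}a_j .$$
By (3.3), $\sum_{k=l}^{J+r}e_k\le C(\Sigma+(r+1)a_J^*)$ for all $r\ge0$. Lemma 3.3 and telescoping therefore give
$$\sum_{k=l+3}^{J+q}s_k^\pm\le C(\Sigma+\delta_l+qa_J^*).$$

Sum (3.8) over $l+3\le k\le J$. Each $a_j$ with $l+q+2\le j\le J$ occurs $q-2$ times on the left. Hence
$$\frac{q-2}{\sqrt q}\Big(\Sigma-\sum_{j=l}^{l+q+1}a_j\Big)\le C_1\big(\Sigma+q\delta_l+qa_J^*\big),$$
with $C_1$ independent of $q$, $l$ and $J$.

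Choose $q$ with $(q-2)/\sqrt q\ge2C_1$. Absorb the term $C_1\Sigma$ into the left side and let $J\to\infty$. Since $a_J^*\to0$, we obtain
$$\sum_{j\ge l}a_j\le C\Big(\delta_l+\sum_{j=l}^{l+q+1}a_j\Big). \tag{3.9}$$

The right side is bounded on our ball and tends to $0$ as $l\to\infty$. For fixed $l$ it is continuous in $\phi$, by Lemma 3.2. Thus $(a_k)$ is stably summable, and by (3.3) so is $(e_k)$. ∎

## 4. Decay of correlations

For disjoint intervals $A,B$, let $T_{A\to B}$ be conditional expectation given $X_B$, acting on mean-zero $L^2$ functions of $X_A$. Its kernel is the density $\rho_{AB}\le K$ of the joint law with respect to the product law. So its Hilbert–Schmidt norm is at most $\sqrt K$.

Suppose at least $N_0$ sites separate $A$ and $B$. By (G2), the joint law is then $K^{-1}$ times the product plus $1-K^{-1}$ times some coupling. The Cauchy–Schwarz inequality gives
$$\|T_{A\to B}\|\le\lambda:=1-K^{-1}. \tag{4.1}$$

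For $n=2^k$ define
$$b_k^+=\|T_{(-n,0]\to(n,\infty)}\|_{HS},\qquad b_k^-=\|T_{(n,2n]\to(-\infty,0]}\|_{HS},\qquad b_k=b_k^++b_k^- .$$

**Proposition 4.1.** The sequence $(b_k)$ is stably summable.

*Proof.* Let $A\subset(a',a]$, $J=(a,b]$ and $B\subset(b,b']$, and write $\Delta=\Delta(a',a;b,b')$. The measure $e^{-\Delta}\mu$ makes the two sides conditionally independent given $X_J$. Thus, for functions $F$ of $X_A$ and $G$ of $X_B$,
$$E[FGe^{-\Delta}]=E\big[E(F\mid X_J)\,E(G\mid X_J)\big].$$
It follows that $T_{A\to B}-T_{J\to B}T_{A\to J}$ is represented by the kernel $\rho_{AB}\,E[1-e^{-\Delta}\mid X_A,X_B]$. By (3.5),
$$\|T_{A\to B}-T_{J\to B}T_{A\to J}\|_{HS}^2\le C(a-a')\sum_{d>|J|}c_d . \tag{4.2}$$
The bound does not depend on $b'$, so it also holds when $B$ is a half-line.

Now take $n=2^k\ge N_0$ and
$$A=(-4n,0],\quad J=(0,n],\quad J'=(2n,3n],\quad B=(4n,\infty).$$
Apply (4.2) to $(A,J,B)$ and then to $(J,J',B)$. This gives
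$$\|T_{A\to B}-T_{J'\to B}\,T_{J\to J'}\,T_{A\to J}\|_{HS}\le Ce_k .$$
Here $\|T_{J'\to B}\|_{HS}=b_k^+$, $\|T_{J\to J'}\|\le\lambda$ and $\|T_{A\to J}\|\le1$. Hence
$$b^+_{k+2}\le\lambda b_k^++Ce_k .$$
The mirror argument gives the same inequality for $b_k^-$. Iterate, and apply Proposition 3.4. ∎

**Proof of Theorem 3.** Assume $\|g\|_2=1$. Put $g_i=g\circ\sigma^i$ and
$$G(n)=\sum_{|d|\le n}|E[gg_d]|,\qquad\tau(d)=\|\mathcal L^dg\|_2=\|E[g\mid\mathcal F(d,\infty)]\|_2 .$$
The sequence $\tau$ is nonincreasing. The Gram matrix of any $n$ consecutive $g_i$ has norm at most $G(n)$.

Let $n=2^k\ge r$. The $n$ functions $g_i$ with $-2n\le i<-n$ depend only on $(-2n,0]$. Therefore
$$n\,\tau(4n)^2\le\sum_i\|T_{(-2n,0]\to(2n,\infty)}\,g_i\|_2^2\le b_{k+1}^2\,G(n). \tag{4.3}$$
For a suitable choice of signs,
$$\sum_{4n<d\le8n}|E[gg_d]|=E\Big[g\sum_{4n<d\le8n}\pm g_d\Big]\le\tau(4n)\sqrt{4nG(4n)}\le2b_{k+1}G(4n).$$
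So $G(8n)\le(1+4b_{k+1})G(4n)$.

For the least dyadic $n\ge r$ we have $G(4n)\le16r$. Proposition 4.1 now gives $\sup_nG(n)\le Cr$, which is the first claim.

Inserting this in (4.3) gives $2^{k/2}\tau(2^{k+2})\le C\sqrt r\,b_{k+1}$ for $2^k\ge r$. Sum over $k$, using the monotonicity of $\tau$, and use $\tau(d)\le1$ for $d\le8r$. This gives the second claim. ∎

## 5. Proof of Theorem 1

### Step 1: convergence of the variance

We use a dyadic recursion in the manner of [Ib]. Let $\|\psi\|\le1$ and $x_k=(\operatorname{Var}\psi_{2^k})^{1/2}$. Almost additivity gives
$$\psi(-2^k,2^k)=\psi(-2^k,0)+\psi(0,2^k)+O(1),$$
$$\psi(0,2^k)=\sum_{0\le j<k}\psi(2^j,2^{j+1})+O(k+1),$$
and the mirror formula for $\psi(-2^k,0)$.

By the definition of $b_k$, the covariance of $\psi(-2^{i+1},-2^i)$ and $\psi(2^j,2^{j+1})$ is at most $b_{\max(i,j)}x_ix_j$ in absolute value. Hence
$$|x_{k+1}^2-2x_k^2|\le C\sum_{i\le j<k}b_jx_ix_j+C(k+1)\sum_{j\le k}x_j+C(k+1)^2 . \tag{5.1}$$

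Put $y_k=\max(1,\max_{j\le k}2^{-j}x_j^2)$. Then (5.1) gives
$$|2^{-k-1}x_{k+1}^2-2^{-k}x_k^2|\le r_ky_k,\qquad r_k=C\sum_{j<k}2^{j-k}b_j+C(k+1)^22^{-k/2}.$$
The sequence $(r_k)$ is stably summable. Since $y_0=1$ and $y_{k+1}\le(1+r_k)y_k$, we get $y_k\le C$.

Define symmetric bilinear forms on $\mathcal Q$ by
$$V^k_\phi(\psi,\chi)=2^{-k}\operatorname{Cov}_\phi(\psi_{2^k},\chi_{2^k}).$$
By polarization, $\|V_\phi^{k+1}-V_\phi^k\|\le Cr_k(\phi)$. So $V_\phi^k$ converges in norm to a form $V_\phi$. Each $V_\phi^k$ is continuous in $\phi$, by Lemma 2.2. Stable summability therefore gives the joint limit
$$\|V^k_{\phi'}-V_\phi\|\to0\qquad\text{as }k\to\infty\text{ and }\phi'\to\phi . \tag{5.2}$$
In particular, $\phi\mapsto V_\phi$ is continuous.

### Step 2: differentiability

The sequence $E_\phi\psi_n$ is additive up to an error $\|\psi\|$. Hence $\alpha_\phi(\psi)=\lim\frac1nE_\phi\psi_n$ exists, and $|E_\phi\psi_n-n\alpha_\phi(\psi)|\le\|\psi\|$.

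Fix $\phi$. For $n=2^k$ and $\|\eta\|<1$ put
$$\Lambda_n(\eta)=\tfrac1n\log E_\phi e^{\eta_n},$$
and let $\nu_n^\eta$ be the probability measure on $W_n$ proportional to $e^{\eta}\mu_\phi$. The function $\Lambda_n$ is smooth, with
$$D\Lambda_n(\eta)\psi=\tfrac1nE_{\nu_n^\eta}\psi_n,\qquad D^2\Lambda_n(\eta)(\psi,\psi)=\tfrac1n\operatorname{Var}_{\nu_n^\eta}\psi_n .$$

By Lemma 2.2, $\Lambda_n(\eta)\to P(\phi+\eta)-P(\phi)$ uniformly. The same lemma shows that the density of $\nu_n^\eta$ with respect to the marginal of $\mu_{\phi+\eta}$ lies between $e^{-2\varepsilon(\|\eta\|)}$ and $e^{2\varepsilon(\|\eta\|)}$.

The variance bound of Step 1 then gives $\|D\Lambda_n(\eta)-\alpha_{\phi+\eta}\|=O(n^{-1/2})$, uniformly in $\eta$. So $P$ is $C^1$ and $DP(\phi)=\alpha_\phi$.

Since $\operatorname{Var}Y=\inf_cE(Y-c)^2$, variances under $\nu_n^\eta$ and under $\mu_{\phi+\eta}$ differ by a factor at most $e^{2\varepsilon(\|\eta\|)}$. By (5.2),
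$$\|D^2\Lambda_n(\eta)-V_\phi\|\to0\qquad\text{as }n\to\infty\text{ and }\eta\to0 .$$
Let $n\to\infty$ in the identity
$$D\Lambda_n(\eta)-D\Lambda_n(0)=\int_0^1D^2\Lambda_n(t\eta)(\eta,\cdot)\,dt .$$
We obtain $\|DP(\phi+\eta)-DP(\phi)-V_\phi(\eta,\cdot)\|=o(\|\eta\|)$. Thus $P$ is $C^2$ and $D^2P(\phi)=V_\phi$.

### Step 3: the central limit theorem

We prove a locally uniform version, which is needed in Section 6. Now $n$ runs over all positive integers. Let $\phi^{(n)}\to\phi$ and $t\in\mathbb R$.

Use Lemma 2.2, based at $\phi$, for both $\phi^{(n)}$ and $\phi^{(n)}+t\psi/\sqrt n$. Compare the two resulting densities and integrate over $W_n$. With Taylor's formula this gives
$$\begin{aligned}\log E_{\phi^{(n)}}e^{t\psi_n/\sqrt n}&=n\big[P(\phi^{(n)}+t\psi/\sqrt n)-P(\phi^{(n)})\big]+o(1)\\&=t\sqrt n\,DP(\phi^{(n)})\psi+\tfrac12t^2V_\phi(\psi,\psi)+o(1).\end{aligned}$$
Convergence of moment generating functions for all real $t$ implies that, under $\mu_{\phi^{(n)}}$,
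$$\frac{\psi_n-nDP(\phi^{(n)})\psi}{\sqrt n}\ \Longrightarrow\ \mathcal N\big(0,V_\phi(\psi,\psi)\big), \tag{5.3}$$
with convergence of all moments. In particular, the variance formula holds along all integers.

### Step 4: nondegeneracy

In this step constants may depend on $\phi$ and $\psi$. A trivial $\psi$ clearly has $V_\phi(\psi,\psi)=0$. For the converse we distinguish two cases.

*Suppose $(x_k)$ is unbounded.* By (G3) and the argument for (4.1), there is a gap $r$ across which all correlation coefficients are at most $1/10$ in absolute value. Since
$$\psi_{2n}=\psi(0,n)+\psi(n+r,2n+r)+O(r),$$
we get $x_{k+1}\ge\sqrt{1.8}\,x_k-C$. As $(x_k)$ is unbounded, it follows that $x_{k+1}\ge1.3\,x_k>0$ for all large $k$.

For large $k$ we therefore have $x_j\le C(1.3)^{j-k}x_k$ for all $j\le k$, and $x_k^{-1}\le C(1.3)^{-k}$. Dividing (5.1) by $x_k^2$ shows that
$$x_{k+1}^2=2x_k^2(1+\epsilon_k),\qquad\sum_k|\epsilon_k|<\infty,\quad1+\epsilon_k>0 .$$
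Hence $V_\phi(\psi,\psi)=\lim2^{-k}x_k^2>0$.

*Suppose $(x_k)$ is bounded.* Given $n$, choose a dyadic $N>n+N_0$ and write $\psi_N=\psi_n+\psi(n+N_0,N)+O(1)$. By (4.1), the variance of the sum of the two main terms is at least $(1-\lambda)\operatorname{Var}\psi_n$. So $\sup_n\operatorname{Var}\psi_n<\infty$. After subtracting $\alpha_\phi(\psi)|w|$ from $\psi$, we have $\sup_n\|\psi_n\|_2<\infty$.

Let $F\ge0$ be a bounded function of $X_1,\dots,X_n$ with $EF=1$. For $0<j<N-n$, split $\psi_N$ at $j$ and $j+n$. The upper bound in (G2) gives
$$\big|E[\psi_N\,F\circ\sigma^j]-E[\psi_nF]\big|\le C,$$
with $C$ independent of $F,n,j,N$.

Average over $j$ and let $N\to\infty$. The averages of $F\circ\sigma^j$ tend to $1$ in $L^2$, so $|E[\psi_nF]|\le C$. Since $F$ is arbitrary, $\sup_n\|\psi_n\|_\infty<\infty$. Thus $\psi$ is trivial. ∎

## 6. Proof of Theorem 2

For $h>0$ put
$$\nabla_hp(\beta)=h^{-2}\big(p(\beta+3h)-3p(\beta+2h)+3p(\beta+h)-p(\beta)\big).$$
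If $p\in C^2$, this is the difference of two weighted averages of $p''$ over $[\beta,\beta+3h]$.

For $\kappa\in\mathbb N$, let $\mathcal E_\kappa$ be the set of $f\in\mathcal E$ for which some $\beta$ with $1/\kappa\le|\beta|\le\kappa$ satisfies
$$|\nabla_hp_f(\beta)|+|\nabla_hp_f(\beta+h)|\le\kappa\,\omega(4h)\qquad\text{for all }0<h\le1/\kappa . \tag{6.1}$$
This set is closed, by continuity of $P$ and compactness of the range of $\beta$. Every $f$ violating the conclusion of the theorem lies in some $\mathcal E_\kappa$. It therefore suffices to show that each $\mathcal E_\kappa$ has empty interior.

The potentials with $\phi_f$ trivial form a linear subspace. It is proper, because some continuous function of finitely many coordinates has different averages on two periodic orbits. So the nontrivial potentials are dense.

Fix a nontrivial $f$ and write $p=p_f$. By Theorem 1, $p''>0$. For $0<\epsilon\le1$ define
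$$g_n(x)=\frac\epsilon n\cos\frac{\phi_f(x_1\cdots x_n)}{\sqrt n}.$$
This is a continuous function of $n$ coordinates, so $\|g_n\|_{\mathcal E}\le3n\|g_n\|_\infty\le3\epsilon$. We claim that, for every sufficiently small $\epsilon$, some $f+g_n$ lies outside $\mathcal E_\kappa$. This will finish the proof.

By Theorems 1 and 3, $D^2P(\cdot)(g_n,g_n)\le Cn\|g_n\|_\infty^2\le C\epsilon^2/n$ on bounded sets. Taylor's formula gives, for $|\beta|\le\kappa+1$,
$$p_{f+g_n}(\beta)=p(\beta)+\beta E_{\beta\phi_f}\,g_n+O(\epsilon^2/n), \tag{6.2}$$
with a constant depending only on $f$ and $\kappa$.

Suppose $f+g_n\in\mathcal E_\kappa$ for all $n$, with (6.1) holding at $\beta_n$. Pass to a subsequence along which $\beta_n\to\beta_*$. Put
$$s=p''(\beta_*),\qquad h=\frac{\pi}{2s\sqrt n},\qquad\vartheta_n=\sqrt n\,p'(\beta_n).$$
For $0\le j\le4$ we have $\sqrt n\,p'(\beta_n+jh)=\vartheta_n+j\pi/2+o(1)$. Hence (5.3) gives
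$$E_{(\beta_n+jh)\phi_f}\,g_n=\frac\epsilon n\Big(e^{-s/2}\operatorname{Re}\big(e^{i\vartheta_n}i^j\big)+o(1)\Big).$$

Continuity of $p''$ gives $\nabla_hp(\beta_n+jh)\to0$. So by (6.2), for $j=0,1$,
$$\nabla_hp_{f+g_n}(\beta_n+jh)=\frac{4s^2}{\pi^2}\Big(\epsilon\beta_*e^{-s/2}\operatorname{Re}\big[e^{i\vartheta_n}i^j(i-1)^3\big]+O(\epsilon^2)\Big)+o(1).$$

For every complex $z$ we have $|\operatorname{Re}z|+|\operatorname{Re}(iz)|\ge|z|$. Also $s$ and $|\beta_*|$ are bounded above and away from zero in terms of $f$ and $\kappa$. The left side of (6.1) for $f+g_n$ is therefore at least $c\epsilon-C\epsilon^2-o(1)$, with $c,C>0$ depending only on $f$ and $\kappa$. The right side tends to $0$. For $\epsilon<c/C$ this is a contradiction. ∎

## 7. Proof of Corollary 4

Fix a finite symmetric generating set of $\Gamma$. We use three known facts.

1. There is a finite directed graph, Cannon's automaton, whose edges are labelled by generators and whose vertices are all reachable from an initial vertex. Paths from the initial vertex spell geodesic words and correspond bijectively to elements of $\Gamma$.
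2. Let $\mathcal C$ be a strongly connected component of maximal spectral radius, and let $\Gamma_{\mathcal C}$ be the set of elements spelled by paths in $\mathcal C$. Then $\Gamma=F\,\Gamma_{\mathcal C}F$ for some finite set $F$. See [GMM, proof of Lemma 4.6] or [Ca, Lemma 2.16].
3. Every $d\in\mathcal D_\Gamma$ is additive along word geodesics up to a bounded error. This follows from the Morse lemma [CT, §2]. (Adding $1$ to the distance between distinct points turns a pseudometric into a metric.)

Let $\pi_0$ be the period of $\mathcal C$. Take as letters the paths of length $\pi_0$ in $\mathcal C$ that start in one fixed cyclic class. With concatenation as admissibility, this is a shift of type (S).

Let $\bar w\in\Gamma$ be the element spelled by a word $w$. By fact 1, the map $w\mapsto\bar w$ has uniformly bounded fibres. By fact 2, after enlarging $F$, every element of $\Gamma$ lies in some $F\bar wF$. By fact 3, the functions $\psi(w)=d(o,\bar w)$ and $\psi_*(w)=d_*(o,\bar w)$ belong to $\mathcal Q$.

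The series defining $\theta$ therefore converges exactly when $\sum_we^{-a\psi_*(w)-b\psi(w)}$ does. Since $\psi(w)\ge c|w|-C$ for some $c>0$, we have $DP(\cdot)\psi\ge c$. Thus $\theta(a)$ is the unique solution of
$$P(-a\psi_*-\theta(a)\psi)=0 .$$
By Theorem 1 and the implicit function theorem, $\theta$ is $C^2$.

Put $\chi=\psi_*+\theta'(a)\psi$. Differentiating the equation once and twice gives
$$DP\,\chi=0,\qquad\theta''(a)\,DP\,\psi=D^2P(\chi,\chi)\ge0,$$
with derivatives taken at $-a\psi_*-\theta(a)\psi$. If $\theta''(a)=0$, then $\chi$ is trivial with mean zero, hence bounded. Then $d_*+\theta'(a)d$ is bounded on $\Gamma$.

For the last assertion, use the shift of reduced words in a free group. The proof of Theorem 2 applies to the closed subspace $\{\psi\in\mathcal Q:\psi(w^{-1})=\psi(w)\}$. This subspace contains a nontrivial element, namely the number of occurrences of one generator and its inverse. The perturbation is now
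$$w\mapsto\sum_v\frac\epsilon n\cos\frac{\psi(v)}{\sqrt n},$$
where the sum runs over all occurrences of subwords $v$ of length $n$ in $w$. It is symmetric and has norm at most $\epsilon$. With $\omega(t)=t$, we obtain a symmetric $\psi$ such that $\beta\mapsto P(\beta\psi)$ has no third derivative at any $\beta\neq0$.

Let $d$ be the word metric. Define a left-invariant $d_*$ by $d_*(o,x)=\psi(x)+N|x|+N$ for $x\ne o$, where $N>3\|\psi\|$. Almost additivity and symmetry show that $d_*$ is a metric quasi-isometric to $d$.

If $v$ is the common prefix of $x$ and $y$, their Gromov product for $d_*$ is $\psi(v)+N|v|+O(1)$. The quantity $\psi(v)+N|v|$ increases along prefixes, so $d_*$ is hyperbolic. Finally $\theta(a)=P(-a\psi)-aN$, which has no third derivative at any $a\ne0$. ∎
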